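\documentclass{amsart}
\usepackage{amssymb,amsmath,enumerate}

\newtheorem{question}{Question}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\def\Prob{\mathbf P}
\def\E{\mathbf E}
\def\eps{\epsilon}

\title[Repeating patterns and universality]{Repeating patterns determine the universality threshold of random permutations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, to first order, a random permutation contains all permutations of length $k$ at once as soon as it is likely to contain each of them separately, and that this happens at length $(\kappa+o(1))k^2$ for an absolute constant $\kappa$. The constant is $\mu_*^{-2}$, where $\mu_*$ is the infimum of the numbers $\mu$ for which the longest subsequence following some repeating pattern has length asymptotic to $\mu\sqrt n$. Alon's conjecture on random superpatterns is therefore equivalent to its version for one permutation at a time, and to a statement about periodic permutations.
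\end{abstract}

\maketitle

\section{Introduction}

The longest increasing subsequence of a random permutation of length $n$ has about $2\sqrt n$ terms \cite{logan-shepp,vershik-kerov}. Stanley \cite{stanley} asked what happens when ``increasing'' is replaced by another periodic rule. Abrams, Babson, Landau, Landau and Pommersheim \cite{abllp} showed that for a large class of repeating patterns the length is linear in $n$ and asymptotically Gaussian. At the other extreme, they showed that the expected length is at least $n^{1/2-\eps}$ for every repeating pattern. This paper is about that extreme. We show that the slowest repeating patterns govern a question which looks much larger: how long must a random permutation be in order to contain \emph{every} permutation of length $k$?

A permutation with this property is called \emph{$k$-universal}. The increasing permutation shows that a random permutation needs length at least $(1/4-o(1))k^2$, and in 1999 Alon conjectured that $(1/4+o(1))k^2$ is enough (see \cite{arratia}). The analogous statement for graphs is a theorem of Alon \cite{alon}: a random graph contains all $k$-vertex induced subgraphs once it is large enough to contain a clique and an independent set of that size. For permutations the best published upper bound is $2000k^2\log\log k$, by He and Kwan \cite{he-kwan}. They also state a weaker conjecture, that each single permutation of length $k$ is likely to appear by length $(1/4+o(1))k^2$ \cite[Conjecture 5.3]{he-kwan}. Altschuler, Dubroff and Tikhomirov \cite{adt} proved this with $0.50568$ in place of $1/4$, using an online algorithm.

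Alon's conjecture makes three assertions. The threshold divided by $k^2$ converges. Asking for all $k!$ permutations at once costs no more, to first order, than asking for the hardest one. And the hardest one is monotone. We prove the first two, and we prove the third with ``periodic'' in place of ``monotone'': the limit is approached by the permutations $\sigma\oplus\sigma\oplus\cdots$ obtained by repeating a fixed permutation $\sigma$ along the diagonal. This gives a formula for the limit. We do not determine its numerical value, and we do not claim that it is $1/4$.

The heart of the paper is a transfer principle. If each permutation of length $k$ appears at length $ck^2$ with probability merely $e^{-o(k)}$, then with high probability all of them appear at length $(c+\eps)k^2$. The hypothesis supplies no algorithm for finding a copy, so we have to build one.

The proof has three steps. For random \emph{words}, a martingale argument turns a small probability into a large one at little cost. To reach words we need copies whose heights are well spaced. We get these by applying the hypothesis to a slightly longer permutation, which carries an increasing ``ruler'' between its values. Next we convert the resulting probability bound into a search which proceeds one short window at a time and rarely fails in any given window. Finally, to beat the union bound over $k!$ permutations, we run the search $k$ times. Each run should avoid the places where earlier runs failed. Where it cannot, we cut the offending window loose from the rest of the permutation. What is then required of that window has such a short description that it can be checked for all permutations in advance.

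The use of repeated searches, on the event that no row has a long empty stretch, comes from \cite{he-kwan}. The martingale argument is due to Aldous \cite{aldous}. Other borrowed ideas are credited where they are used. We end with some open problems.

\section{Notation}

Write $[k]=\{1,\dots,k\}$. The \emph{order} of a sequence of distinct numbers is the permutation which ranks them. A sequence \emph{contains} $\pi\in S_k$ if it has a subsequence of distinct terms with order $\pi$. Random permutations are uniform, logarithms are natural, and ``with high probability'' means with probability tending to $1$.

\begin{definition}[{\bf Repeating pattern} \cite{abllp}]
A \emph{repeating pattern} $w$ is a periodic list of nonempty sets $W_1,W_2,\ldots\subseteq S_r$ such that the last $r-1$ terms of each member of $W_i$ have the same order as the first $r-1$ terms of some member of $W_{i+1}$. A sequence \emph{follows} $w$ if any $r$ consecutive terms, starting with the $i$th, have their order in $W_i$. We write $L^w_n$ for the length of the longest subsequence following $w$ in a random permutation of length $n$.
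\end{definition}

Every repeating pattern is followed by permutations of every length. For a permutation $\sigma$, let $\sigma^{\oplus q}$ consist of $q$ copies of $\sigma$, each above and to the right of the one before, and let $\sigma^{[k]}$ be the order of the first $k$ terms of $\sigma^{\oplus k}$. The windows of size $2|\sigma|$ in these permutations define a repeating pattern $w_\sigma$. For $k\ge2|\sigma|$, the only member of $S_k$ following $w_\sigma$ is $\sigma^{[k]}$.

We use two other random models.
\begin{itemize}
\item The \emph{Poisson set} in a rectangle is a Poisson process of intensity $1$. Its heights, read from left to right, give a random permutation whose length is Poisson with mean the area $A$. Let $p_\pi(A)$ be the probability that it contains $\pi$. When $A$ is of order $k^2$, the length is within a factor $1\pm\eps$ of $A$ except with probability $e^{-\Omega(k^2)}$, so we may pass freely between the Poisson and fixed length models.
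\item In the \emph{random word of duration $t$} over $[m]$, the letters arrive at the times of $m$ independent rate one Poisson processes on $[0,t)$. This is the Poisson set in $[0,t)\times[0,m)$, cut into $m$ \emph{rows} of height $1$. If the word contains $\pi$, then so does the Poisson set.
\end{itemize}

We need two standard facts about increasing events for a Poisson process $\xi$ in a bounded region. The \emph{BK inequality} says that the probability that $\xi$ has pairwise disjoint subsets satisfying $\mathcal A_1,\dots,\mathcal A_j$ respectively is at most $\prod_i\Prob(\mathcal A_i)$; see \cite{vdberg} and \cite[Appendix C]{gouere-theret}. The \emph{Margulis--Russo formula} says that the derivative of $\Prob(\mathcal A)$ with respect to the intensity is the expected area of the \emph{pivotal set} $\{z:\xi\notin\mathcal A,\ \xi\cup\{z\}\in\mathcal A\}$; see \cite[Chapter 19]{last-penrose}.

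\section{Main results}

Fix $\sigma$. The largest $q$ for which the Poisson set in $[0,L]^2$ contains $\sigma^{\oplus q}$ is superadditive along the diagonal, and is at most the length of the longest increasing subsequence. As in Hammersley's argument \cite{hammersley,kingman}, there is therefore a finite constant $\mu(\sigma)$ with
\begin{equation}\label{e:lln}
L^{w_\sigma}_n/\sqrt n\longrightarrow\mu(\sigma)\quad\text{in probability.}
\end{equation}
For the permutation of length one, $\mu=2$. Any $\pi\in S_k$ can be found by waiting for a point in row $\pi(1)$, then in row $\pi(2)$, and so on. This takes time $(1+o(1))k$, so $\mu(\sigma)\ge1$ for every $\sigma$. Put
\[
\mu_*=\inf_\sigma\mu(\sigma),\qquad \kappa=\mu_*^{-2}\in[1/4,1].
\]

\begin{theorem}\label{thm:main}
Let $\eps>0$.
\begin{enumerate}[(a)]
\item With high probability, a random permutation of length $n\ge(\kappa+\eps)k^2$ is $k$-universal.
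\item There is a permutation $\sigma$, depending only on $\eps$, such that with high probability a random permutation of length $n\le(\kappa-\eps)k^2$ does not contain $\sigma^{[k]}$.
\end{enumerate}
\end{theorem}

Part (b) is immediate from \eqref{e:lln}. Part (a) will be deduced from the following transfer principle.

\begin{theorem}\label{thm:transfer}
Let $c>0$. Suppose that a random permutation of length $\lfloor ck^2\rfloor$ contains each $\pi\in S_k$ with probability at least $e^{-o(k)}$, uniformly in $\pi$. Then for every $c'>c$, a random permutation of length $\lfloor c'k^2\rfloor$ is $k$-universal with high probability.
\end{theorem}

Let $n(\pi)$ be the least length at which a random permutation contains $\pi$ with probability at least $1/2$. Let $n_k$ be the least length at which it is $k$-universal with probability at least $1/2$. Since $n(\sigma^{[k]})\le\max_\pi n(\pi)\le n_k$, Theorem \ref{thm:main} gives the following.

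\begin{corollary}\label{c:limits}
We have
\[
\lim_{k\to\infty}\frac{n_k}{k^2}=\lim_{k\to\infty}\ \max_{\pi\in S_k}\frac{n(\pi)}{k^2}=\kappa .
\]
In particular Alon's conjecture, its version for one permutation at a time, and the statement that $\mu(\sigma)\ge2$ for every $\sigma$ are equivalent.
\end{corollary}

Every bound for single permutations thus becomes a bound for universality; for example, \cite{adt} gives $\kappa\le0.50568$. We also obtain the optimal form of the general lower bound in \cite{abllp}.

\begin{corollary}
For every $\eps>0$, with high probability $L^w_n\ge(\mu_*-\eps)\sqrt n$ for all repeating patterns $w$ simultaneously. This fails if $\mu_*$ is replaced by any larger constant.
\end{corollary}

Until Theorem \ref{thm:transfer} is proved, we fix $0<\eps<1/10$ and a constant $c$ satisfying its hypothesis in the Poisson form
\begin{equation}\label{e:hyp}
\min_{\pi\in S_k}p_\pi(ck^2)\ge e^{-o(k)} .
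\end{equation}
Constants may depend on $c$ and $\eps$ but not on $k$ or $\pi$, and $k$ is always sufficiently large.

\section{Boosting}

Call a set of words \emph{increasing} if it is closed under inserting letters. The next lemma is an exponential version of an argument of Aldous \cite{aldous}; a similar version for growth processes is \cite[Proposition 4.1]{sudijono}.

\begin{lemma}[Boosting]\label{l:boost}
Let $\mathcal U$ be an increasing set of words over $[m]$, and suppose that the random word of duration $t$ lies in $\mathcal U$ with probability at least $e^{-h}$. If $0<\delta\le1$, $g\ge0$ and
\[
t'\ge(1+\delta)t+6(h+g)/\delta,
\]
then the random word of duration $t'$ lies in $\mathcal U$ with probability at least $1-e^{-g}$.
\end{lemma}

\begin{proof}
Let $U_x$ be the word at time $x$, and let $\tau$ be the time at which it enters $\mathcal U$. Let $V(u)$ be the expected time to enter $\mathcal U$ starting from the word $u$. Then $V$ is bounded by the length of any member of $\mathcal U$. For $u\notin\mathcal U$ and a letter $i$, put $\Delta_i=V(u)-V(ui)$. These numbers are nonnegative because $\mathcal U$ is increasing. Conditioning on the next letter gives $V(u)=\frac1m+\frac1m\sum_iV(ui)$, that is, $\sum_i\Delta_i=1$. Hence each $\Delta_i$ lies in $[0,1]$, and for every real $\alpha<1$ convexity gives
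\[
\sum_i\big((1-\alpha)^{\Delta_i}-1\big)\le-\alpha .
\]
So $e^{\alpha x}(1-\alpha)^{-V(U_x)}$, stopped at $\tau$, is a nonnegative supermartingale, and $\E e^{\alpha\tau}\le(1-\alpha)^{-\E\tau}$. Taking $\alpha=\mp\theta$ with $\theta=\delta/3$, we get
\[
e^{-h}\le\Prob(\tau\le t)\le e^{\theta t}(1+\theta)^{-\E\tau},\qquad
\Prob(\tau>t')\le e^{-\theta t'}(1-\theta)^{-\E\tau}.
\]
Since $-\log(1-\theta)\le\frac{1+\theta}{1-\theta}\log(1+\theta)\le(1+\delta)\log(1+\theta)$, it follows that
\[
\log\Prob(\tau>t')\le-\theta t'+(1+\delta)(\theta t+h)\le-g.\qedhere
\]
\end{proof}

\section{Spacing}

A \emph{copy} of $\pi$ is a list of points $(x_i,y_i)$ with $x_1<\dots<x_k$ whose heights have order $\pi$. Its \emph{$j$th gap} is the difference between its $(j+1)$st and $j$th smallest heights. If all gaps are at least $\eta$, the copy survives when the square is cut into rows of height $\eta$. The resulting word has duration of order $\eta k$, so Lemma \ref{l:boost} is useful only if such a copy exists with probability $e^{-h}$ where $h$ is much smaller than $\eta k$. In this section we arrange this.

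\subsection{Spreading out large gaps}
Call a copy \emph{$(s,G)$-spaced} if its $j$th gap is at least $G$ whenever $s$ divides $j$. We compare two models by interpolating between them, in the manner of Aizenman and Grimmett \cite{aizenman-grimmett}.

\begin{lemma}\label{l:slide}
Let $\theta=\eps/4$. Suppose that the Poisson set in $[0,L]\times[0,H]$ contains an $(s,G)$-spaced copy of $\pi$ with probability $p$. Then with probability at least $p$, a Poisson process of intensity $1+\eps$ in $[0,L]\times[0,H+G]$ contains a copy of $\pi$ whose gaps are all at least $G\theta^s$.
\end{lemma}

\begin{proof}
For $r\in[s]$ put $\beta_r=G\theta^{s-r+1}$ and $I_r=[2\theta\beta_r,\beta_r]$. Let $r(i)\in[s]$ be congruent to $\pi(i)$ modulo $s$. For $0\le\lambda\le1$ take independent Poisson processes: $\xi_1$ of intensity $1-\lambda$ in the first rectangle, and $\xi_2$ of intensity $(1+\eps)\lambda$ in the second. Let $\mathcal A$ be the event that some $(s,G)$-spaced copy $(x_i,y_i)$, made of arbitrary points of the first rectangle, has the following property: for each $i$, either $(x_i,y_i)\in\xi_1$, or $\xi_2$ has a point in $\{x_i\}\times(y_i+I_{r(i)})$.

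At $\lambda=0$ the probability of $\mathcal A$ is $p$. At $\lambda=1$ the event $\mathcal A$ yields a copy in $\xi_2$ with all gaps at least $\beta_1$, because $\min I_{r+1}-\max I_r=\beta_r$ and $G-\max I_s\ge\beta_1$. It remains to show that $\Prob(\mathcal A)$ is nondecreasing in $\lambda$. Its derivative is $\E[(1+\eps)|B_2|-|B_1|]$, where $B_j$ is the pivotal set for $\xi_j$.

If $(x,y)\in B_1$, then $(x,y)$ is the $i$th point of some copy whose other points are already accounted for. So $B_2$ contains $\{x\}\times[y+2\theta\beta,y+\beta]$, where $\beta=\beta_{r(i)}$. Fix $x$, and consider the components of the interior of the vertical section of $B_2$. The component $J$ containing $(y+2\theta\beta,y+\beta)$ has length at least $(1-2\theta)\beta$. Hence $y$ is covered once we extend each $J$ downward by $2\theta|J|/(1-2\theta)$. Integrating over $x$ gives $|B_1|\le|B_2|/(1-2\theta)\le(1+\eps)|B_2|$.
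\end{proof}

\subsection{Rulers}
To produce spaced copies we use the following covering lemma, which is proved in the appendix. Its point is that the area of a tube, multiplied by the logarithm of the number of tubes, can be made an arbitrarily small multiple of $L^2$.

\begin{lemma}[Tubes]\label{l:tubes}
Let $K\ge3$ be an integer and let $L\ge K^{K^2}$. For each scale $\ell\in\{K,K^2,\dots,K^{K^2}\}$ there is a family of at most $(50K)^{3L/\ell}$ plane sets, called tubes, each of area at most $12L\ell/K$, such that every finite increasing sequence of points in $[0,L]^2$ lies in a tube of some scale.
\end{lemma}

\begin{proposition}[Spacing Proposition]\label{p:spacing}
There is a constant $C$ such that for each $\pi\in S_k$ there are an integer $m$ and a real number $T$ with
\[
k\le m\le Ck,\qquad k/C\le T\le Ck,\qquad mT\le(1+\eps)^6ck^2,
\]
for which the random word of duration $T$ over $[m]$ contains $\pi$ with probability at least $e^{-\eps^2T/40}$. For a given $k$, the pair $(m,T)$ takes at most $C$ values.
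\end{proposition}

\begin{proof}
Let $s=\lceil1/\eps\rceil$, $\theta=\eps/4$ and $L=(1+\eps)\sqrt c\,k$. Choose an integer constant $K\ge3$ with
\begin{equation}\label{e:K}
\frac{144\log(50K)}{K\eps\theta^s}\le\frac{\eps^2}{40}.
\end{equation}
Form $\pi^+$ by placing to the left of $\pi$ an increasing sequence of $\lfloor k/s\rfloor$ new terms, the \emph{ruler}, whose $j$th term has value $js+\frac12$. Its length is at most $(1+\eps)k$. By \eqref{e:hyp}, the Poisson set in $[0,L]^2$ contains $\pi^+$ with probability $p\ge e^{-o(k)}$.

The probability that two of the points have abscissae within $p/(2L^3)$ of each other is at most $p/2$. Outside this event, the ruler of any copy is separated from the rest by a vertical line at a multiple of $p/(2L^3)$, and there are only $e^{o(k)}$ such lines. So we can fix a line, a scale $\ell$ and a tube of that scale such that, writing
\[
h=(3L/\ell)\log(50K),\qquad A=12L\ell/K,
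\]
the following has probability at least $e^{-h-o(k)}$: there is a copy of $\pi^+$ whose ruler lies in the tube and left of the line, and whose other points lie right of the line.

Here $h=\Omega(k)$, $h\le L$ and $A\ge12L$. The tube holds more than $2A$ points with probability at most $e^{-A/3}\le e^{-4h}$. Discard this event and condition on the points left of the line, which are independent of those on the right. We obtain a \emph{fixed} set $Y$ of at most $2A$ heights such that, with probability at least $e^{-2h}$, the Poisson set in $[0,L]^2$ contains a copy of $\pi$ with a member of $Y$ inside every $s$th gap.

Now cut the square at each height in $Y$ and insert a horizontal strip of height $G=\eps L/(2A)=\eps K/(24\ell)$, filled with new Poisson points. As $Y$ is fixed, the result is again a Poisson set. Thus the Poisson set in $[0,L]\times[0,(1+\eps)L]$ contains an $(s,G)$-spaced copy of $\pi$ with probability at least $e^{-2h}$.

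Apply Lemma \ref{l:slide}, and cut the resulting rectangle into strips of height $\eta=G\theta^s$. After rescaling time, we have a random word with
\[
m=\lceil((1+\eps)L+G)/\eta\rceil,\qquad T=(1+\eps)\eta L,
\]
which contains $\pi$ with probability at least $e^{-2h}$. In particular $m\ge k$. By \eqref{e:K},
\[
\frac{2h}{T}\le\frac{4hA}{\eps\theta^sL^2}=\frac{144\log(50K)}{K\eps\theta^s}\le\frac{\eps^2}{40}.
\]
Finally $mT\le(1+\eps)^4L^2$, and $\eta$ is one of $K^2$ positive constants.
\end{proof}

\section{Searching one window at a time}

Fix $\pi\in S_k$ and the pair $(m,T)$ given by Proposition \ref{p:spacing}.

\begin{definition}[{\bf Frame, neighbors, valid}]
Let $b$ and $R$ be positive integers. Cut the positions $[k]$ into consecutive \emph{windows} of size $R$, numbered $1,\dots,N$, and into consecutive \emph{blocks} of size $R^{60}$. The last of each may be shorter. A \emph{frame} is a partition of the positions into \emph{groups}, each carrying an interval of values of $\pi$, together with a \emph{band} for each group. A band is an interval of at most $b$ letters, and is at least as large as its group. The bands are disjoint and are ordered like the values of their groups.

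Two distinct windows are \emph{neighbors} if some group meets both. We require that
\begin{equation}\label{e:far}
\text{neighbors lie in different blocks.}
\end{equation}
A map $\rho:[k]\to[m]$ is \emph{valid} if it sends each group into its band, with $\rho(i)<\rho(j)$ whenever $i,j$ are in the same group and $\pi(i)<\pi(j)$. We write $\rho_a$ for the word spelled by $\rho$ on window $a$.
\end{definition}

If $\rho$ is valid, then $\rho_1\cdots\rho_N$ has order $\pi$. Validity is a separate condition on each group. Let $\Sigma_a$ be the union of the bands of the groups meeting window $a$. Then $|\Sigma_a|\le Rb$, each letter belongs to at most $b$ of the sets $\Sigma_a$, and each window has at most $Rb$ neighbors.

Suppose that we are also given durations $t_1,\dots,t_N$. For words $u_1,\dots,u_a$, let $u_{a+1},\dots,u_N$ be independent random words of durations $t_{a+1},\dots,t_N$, and put
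\[
M(u_1,\dots,u_a)=\Prob\big(\text{some valid $\rho$ has $\rho_i$ a subsequence of $u_i$ for all $i$}\big).
\]
Write $M_0$ for the case $a=0$. Inserting letters into $u_a$ cannot decrease $M$, and letters of $u_a$ outside $\Sigma_a$ have no effect. When $a=N$ the value is $0$ or $1$.

\begin{proposition}\label{p:search}
Let $R_0=\lceil\log^6k\rceil$ and $R_{j+1}=R_j^{60}$. There are constants $b$ and $J$ such that each $\pi$ has a frame with $R\in\{R_0,\dots,R_{J-1}\}$, durations $t_a$, and positive integers $d_a$ with $\sum_ad_a\le(1+3\eps)T$, with the following properties.
\begin{enumerate}
\item $M_0\ge e^{-2}$.
\item If $M(u_1,\dots,u_{a-1})\ge e^{-3}$, then with probability at least $1-k^{-10}$ the random word $u$ of duration $d_a$ satisfies
\begin{equation}\label{e:step}
M(u_1,\dots,u_{a-1},u)\ge(1-1/k)\,M(u_1,\dots,u_{a-1}).
\end{equation}
\item With probability at least $1-k^{-10}$, the random word of duration $d_a$ has $\rho_a$ as a subsequence for some valid $\rho$.
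\end{enumerate}
\end{proposition}

\begin{proof}
\emph{The frame.} Cut $[m]$ into intervals of $b$ letters, the last possibly shorter. An occurrence of $\pi$ in a word determines how many of its letters lie in each interval. If $b$ is a large constant, the number of possible outcomes is at most $(b+1)^{\lceil m/b\rceil}\le e^{\eps^2T/40}$. Fix the outcome most likely to be achieved at duration $T$. It defines groups and bands.

Call a pair of positions in the same group \emph{mixed at level $j$} if, for $R=R_j$, they lie in different windows of one block. The partitions are nested, so each pair is mixed at no more than one level. There are at most $kb$ pairs, so some level $j<J$ has at most $kb/J$ mixed pairs. Take $R=R_j$. The letters used by the groups containing a mixed pair can be chosen in at most $2^{kb^2/J}$ ways, which is at most $e^{\eps^2T/40}$ if $J$ is a large constant. Fix the most likely choice, and split these groups into singletons with one-letter bands. Now \eqref{e:far} holds.

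The random word of duration $T$ has some valid $\rho_1\cdots\rho_N$ as a subsequence with probability at least $e^{-3\eps^2T/40}$. By Lemma \ref{l:boost} with $\delta=\eps$ and $g=1$, this probability is at least $1-1/e$ at duration $(1+2\eps)T$.

\emph{Initial durations.} With probability $1-O(1/k)$, no two letters of this word arrive within time $k^{-4}$ of each other. In that case the subwords $\rho_a$ are separated by multiples of $k^{-4}$, which can be chosen in at most $k^{6N}$ ways. So there are durations with $\sum_at_a\le(1+2\eps)T$ and $M_0\ge k^{-7N}$.

\emph{One step.} Put $\delta=\log^{-2}k$, $D=\log^4k$ and $z(j)=\lfloor j/(10\log k)\rfloor$. Suppose that $M=M(u_1,\dots,u_{a-1})\ge e^{-k}$. We claim that there is an integer $j$, with $0\le j\le1+\log(1/M)$, such that the random word $u$ of duration $(1+\delta)t_a+D(1+z(j))$ satisfies
\begin{equation}\label{e:gain}
M(u_1,\dots,u_{a-1},u)\ge(1-1/k)e^jM
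\end{equation}
with probability at least $1-k^{-10}$.

Indeed, at duration $t_a$ the ratio $Z=M(u_1,\dots,u_{a-1},u)/M$ has mean $1$ and is at most $1/M$. If $\Prob(Z\ge(1-1/k)e^j)<e^{-j}k^{-3}$ for every $j$ in the stated range, then $\E Z\le1-1/k+e(k+2)k^{-3}<1$, which is impossible. So for some $j$ the increasing event \eqref{e:gain} has probability at least $e^{-j}k^{-3}$ at duration $t_a$. Lemma \ref{l:boost} proves the claim, since $6(j+13\log k)/\delta\le D(1+z(j))$.

\emph{Improving the durations.} Suppose that $M_0\ge e^{-h}$ with $h\le7N\log k$. Give each window its own infinite random word. For $a=1,\dots,N$ in turn, choose $j=j_a$ as in the claim, and let $u_a$ be the initial part of the $a$th word of the stated duration. Stop if \eqref{e:gain} fails. Since $(1-1/k)^N\ge1/e$, the value of $M$ stays at least $e^{-h-1}\ge e^{-k}$ until we stop. With probability at least $1/2$ we never stop. In that case $M(u_1,\dots,u_N)=1$, and multiplying the inequalities \eqref{e:gain} gives $\sum_aj_a\le h+1$.

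The vector with coordinates $z_a=z(j_a)$ then has sum at most $(h+1)/(10\log k)$, which is at most $N$. The number of such vectors is at most
\[
(N+1)^{(h+1)/(10\log k)}\le e^{(h+1)/10}.
\]
Fix the most likely one. The deterministic durations $t'_a=(1+\delta)t_a+D(1+z_a)$ satisfy
\[
M'_0\ge\tfrac12e^{-(h+1)/10}\ge e^{-h/10-1},\qquad \sum_at'_a\le(1+\delta)\sum_at_a+2DN .
\]

Repeat this improvement $\lceil\log k\rceil$ times, starting from $h=7N\log k$. The final durations $t_a$ satisfy (1). Put $d_a=\lceil(1+\delta)t_a+D\rceil$. Since $\delta\log k=o(1)$ and $DN\log k=o(k)$, we have $\sum_ad_a\le(1+3\eps)T$. Property (2) follows from the claim, because now $j\le4$ and so $z(j)=0$. By (1), the event in (3) has probability at least $e^{-2}$ at duration $t_a$, and Lemma \ref{l:boost} gives (3).
\end{proof}

From now on each $\pi$ comes with a fixed choice of these data. Note that $R\to\infty$, and that $R$ is bounded by a constant power of $\log k$.

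\section{Layouts}

We now decide where in the plane each window is to be sought. This section does not involve the Poisson set. Divide the plane into unit \emph{cells} and fix an integer $v\ge0$. The letter $i$ will be represented by row $i+v$. For integers $x$ and $d$, let
\[
Q_a(x,d)=[x,x+d)\times(\text{the rows in }\Sigma_a+v).
\]

\begin{definition}[{\bf Layout}]
A \emph{layout} declares each window to be exactly one of \emph{ordinary}, \emph{special} or \emph{wide}, and assigns to it an interval $[x_a,x_a+e_a)$ with integer endpoints, so that:
\begin{itemize}
\item the intervals are disjoint, in order, and contained in $[0,(1+4\eps)T]$;
\item $e_a=R^2$ for wide windows, and $e_a=d_a\le R^2$ for the others;
\item every neighbor of a special window is wide.
\end{itemize}
The \emph{region} of window $a$ is $Q_a(x_a,e_a)$. It has at most $R^4$ cells.
\end{definition}

In the next lemma, $X$ stands for the places where earlier searches failed. We make special the windows which run into $X$. Their neighbors must then be widened, which moves other windows, and these might run into $X$ in turn. Condition \eqref{e:far} is what stops this from happening.

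\begin{lemma}[Layout Lemma]\label{l:layout}
Let $X$ be a union of at most $kR^4$ cells, and let $F$ be a set of at most $R^7$ pairs $(a,x)$. There is a layout in which the regions of the ordinary windows are disjoint from $X$, and $(a,x_a)\notin F$ for every special window $a$.
\end{lemma}

\begin{proof}
Call a row \emph{crowded} if it has more than $R^7$ cells in $X$. There are at most $k/R^3$ such rows. Call window $a$ \emph{slow} if $d_a>R^2$ or if $\Sigma_a+v$ includes a crowded row. Put $f_a=R^2$ for slow windows and $f_a=d_a$ for the others. Then $\sum_af_a\le\sum_ad_a+bk/R$. If $a$ is not slow, its rows have at most $R^9$ cells in $X$, so for each $d$,
\begin{equation}\label{e:few}
Q_a(x,d)\text{ meets $X$ for at most $R^9d$ integers }x .
\end{equation}

Choose independent uniform integers $\zeta_0\in[0,k/R)$ and $\zeta_1,\zeta_2,\ldots\in[0,R^{59})$. If window $a$ lies in the $i$th block, define its \emph{planned start} to be
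\[
y_a=\zeta_0+\zeta_i+2(i-1)R^{59}+\sum_{a'<a}(f_{a'}+1).
\]
Consecutive intervals $[y_a,y_a+f_a)$ are at distance $1$ within a block, and at distance at least $R^{59}$ between blocks.

Declare $a$ special if it is not slow and $Q_a(y_a,d_a)$ meets $X$. By \eqref{e:few} and the randomness of $\zeta_0$, this has probability at most $R^{12}/k$. So the expected number of special windows is at most $R^{12}$.

Put $\Lambda=R^{17}$. Call $a$ \emph{exposed} if one of the windows $a-\Lambda,\dots,a$ lies in the same block as $a$ and is a neighbor of a special window. The expected number of exposed windows is at most $R^{12}\cdot Rb\cdot(\Lambda+1)\le R^{31}$. Suppose that $a$ lies in the $i$th block and is not slow. By \eqref{e:far}, whether $a$ is exposed is determined by the variables other than $\zeta_i$. Given those variables, \eqref{e:few} shows that $Q_a(y_a,2\Lambda)$ meets $X$ with probability at most $2R^{26}/R^{59}$. Hence the following statements fail with probabilities at most $1/R$, $2/R^2$ and $R^8/k$ respectively:
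\begin{enumerate}[(i)]
\item there are at most $R^{13}$ special windows;
\item if $a$ is exposed and not slow, then $Q_a(y_a,2\Lambda)$ is disjoint from $X$;
\item no pair $(a,y_a)$ belongs to $F$.
\end{enumerate}
Fix an outcome for which all three hold. By (ii), no special window is exposed. In particular no two special windows are neighbors.

Declare wide the slow windows and the neighbors of special windows, and declare the remaining nonspecial windows ordinary. This determines the lengths $e_a$. We have $e_a>f_a$ only for neighbors of special windows, so by (i), $\sum_a(e_a-f_a)\le R^{13}\cdot Rb\cdot R^2\le\Lambda$. Set
\[
x_1=y_1,\qquad x_a=\max(y_a,\ x_{a-1}+e_{a-1}).
\]
The delay $x_a-y_a$ is at most $\Lambda$. It vanishes at the first window of each block, since $\Lambda<R^{59}$. If it is positive, it drops by at least $1$ when we pass a window with $e_a=f_a$. Therefore only exposed windows are delayed.

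Special windows thus have $x_a=y_a$, and (iii) applies to them. An ordinary window avoids $X$ by (ii) if it is delayed, and because it is not special otherwise. The last interval ends by time $\sum_ad_a+O(k/R)+O(R^{59})\le(1+4\eps)T$.
\end{proof}

\section{Proof of Main Theorem}

\begin{proof}[Proof of Theorem \ref{thm:transfer}]
The pair $(m,T)$ takes boundedly many values, so it suffices to treat the permutations $\pi\in S_k$ with a given pair. We show that with high probability all of them occur in the Poisson set in
\[
[0,(1+4\eps)T]\times[0,(1+\eps)m].
\]
This rectangle has area at most $(1+\eps)^{11}ck^2$, and $\eps$ is arbitrary, so the theorem will follow. Extend the Poisson set to the whole plane. The \emph{word in} a set $Q_a(x,d)$ is the list of the rows of its points from left to right, with $v$ subtracted from each.

\emph{Two likely events.} Let $\mathcal E_1$ be the event that each of the first $2m$ rows has a point in every interval $[x,x+R_0)$ with $x$ an integer in $[0,k^2]$. It fails with probability $O(k^3e^{-R_0})=o(1)$.

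A \emph{placement} is a pair of integers $(x,v)$ with $0\le x\le k^2$ and $0\le v\le\eps k$. There are at most $k^4$ placements. If $d_a\le R^2$, call a placement \emph{bad} for window $a$ if the word in $Q_a(x,d_a)$ has no subsequence $\rho_a$ with $\rho$ valid. By Proposition \ref{p:search}(3) this has probability at most $k^{-10}$. Let $\mathcal E_2$ be the event that no window of any $\pi$ has more than $R^6$ bad placements.

Which placements are bad depends on $\pi$ and $a$ only through the following data: $d_a$, the size of the window, and, for each position in the window, its band, the size of its group and its rank in the group. For a given $R$ these data take at most $R^3(mb^3)^R\le k^{3R}$ values. The set $Q_a(x,d_a)$ of one placement meets those of at most $2R^2(Rb)^2\le R^5$ placements. So among more than $R^6$ bad placements there are $R$ whose sets are pairwise disjoint. Disjoint sets are independent, so this occurs for some value of the data with probability at most $k^{3R}(k^4k^{-10})^R$. Summing over the $J$ values of $R$, we see that $\mathcal E_2$ holds with high probability.

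On $\mathcal E_2$, averaging over $v$ shows that each $\pi$ has a shift $v\le\eps k$ for which
\begin{equation}\label{e:F}
F=\{(a,x):(x,v)\text{ is bad for }a\}
\end{equation}
has at most $NR^6/(\eps k)\le R^7$ elements.

\emph{Running a layout.} Fix a word $u^*$ which has every word of length $R$ over $[m]$ as a subsequence. It always satisfies \eqref{e:step}. Given $\pi$, $v$ and a layout, define $u_1,\dots,u_N$ in turn. If window $a$ is ordinary and the word in its region satisfies \eqref{e:step}, let $u_a$ be that word. In all other cases let $u_a=u^*$. Say that the layout \emph{fails at $a$} if $a$ is ordinary and the word in its region does not satisfy \eqref{e:step}.

The value of $M$ never falls below $e^{-2}(1-1/k)^N\ge e^{-3}$. The words $u_1,\dots,u_{a-1}$ are determined by the points to the left of $x_a$. So failure at $a$ is determined by those points and the points in the region of $a$. By Proposition \ref{p:search}(2),
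\begin{equation}\label{e:fail}
\Prob(\text{failure at }a\mid\text{the points outside the region of }a)\le k^{-10}.
\end{equation}

Suppose that $\mathcal E_1$ holds, that $(x_a,v)$ is not bad for any special window $a$, and that the layout fails nowhere. We claim that $\pi$ occurs in the rectangle. Since $M(u_1,\dots,u_N)>0$, there is a valid $\rho$ with each $\rho_a$ a subsequence of $u_a$. For each special window $a$, take a valid map whose word on $a$ occurs in the region of $a$, and use it in place of $\rho$ on the groups meeting $a$. Every other window meeting these groups is wide. So the replacements do not conflict, and they do not affect ordinary windows. The resulting map $\rho'$ is valid, and $\rho'_a$ occurs in the region of $a$ whenever $a$ is ordinary or special. By $\mathcal E_1$ the same holds when $a$ is wide. This proves the claim.

\emph{Repeating the search.} Fix $\pi$, $v$ and any set $F$ of at most $R^7$ pairs. For each $X$, fix a layout $\mathcal L(X)$ as in Lemma \ref{l:layout}. Call a sequence $a_1,\dots,a_k$ of windows \emph{admissible} if the following construction can be carried out. Start with $X_0=\emptyset$. At stage $j$, require $a_j$ to be ordinary in $\mathcal L(X_{j-1})$, and let $X_j$ be the union of $X_{j-1}$ and the region of $a_j$ in that layout. Each $X_j$ has at most $kR^4$ cells. An admissible sequence determines its $k$ layouts and $k$ regions without reference to the Poisson set, and the regions are pairwise disjoint.

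Say that the sequence \emph{occurs} if $\mathcal L(X_{j-1})$ fails at $a_j$ for every $j$. Of the $k$ regions, take one which starts farthest to the right. The other $k-1$ failures are determined by the points outside it. By \eqref{e:fail} and induction, the sequence occurs with probability at most $k^{-10k}$. Summing over $\pi$, $v$, $F$ and the sequence, the probability that any admissible sequence occurs is at most
\[
k!\cdot k\cdot k^{4R_J^7}\cdot k^k\cdot k^{-10k}=o(1).
\]

Finally, suppose that $\mathcal E_1$ and $\mathcal E_2$ hold and that some $\pi$ does not occur in the rectangle. Take $v$ and $F$ as in \eqref{e:F}. By the claim, every layout $\mathcal L(X)$ fails somewhere. Choosing a failed window at each stage gives an admissible sequence which occurs. This has probability $o(1)$, and the proof is complete.
\end{proof}

It remains to verify the hypothesis of Theorem \ref{thm:transfer} for every $c>\kappa$. We use a path counting argument of the kind familiar from first passage percolation.

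\begin{proof}[Proof of Theorem \ref{thm:main}(a)]
Let $0<\eps<1$, $\gamma=1/\mu_*\le1$ and $c=(1+\eps)^2\kappa$. Fix a large $k$ and any $\pi\in S_k$. Since $\mu(\pi)\ge\mu_*$, the Poisson set in a square of side $(1+\eps/4)\gamma kq$ contains $\pi^{\oplus q}$ with probability tending to $1$ as $q\to\infty$.

When it does, the $q$ summands lie in boxes $[x_{i-1},x_i]\times[y_{i-1},y_i]$, where $0=x_0\le\dots\le x_q\le(1+\eps/4)\gamma kq$ and likewise for the $y_i$. Enlarge these to
\[
\big[\lfloor x_{i-1}\rfloor,\lfloor x_i\rfloor+1\big]\times\big[\lfloor y_{i-1}\rfloor,\lfloor y_i\rfloor+1\big].
\]
There are at most $\binom{2kq+q}{q}^2\le(9k)^{2q}$ possible lists of enlarged boxes. In each list the widths and heights add up to at most $2(1+\eps/2)\gamma kq$. So at least $\eps q/4$ of the boxes have width plus height at most $2(1+\eps)\gamma k$, and hence area at most $ck^2$. These boxes contain pairwise disjoint copies of $\pi$. By the BK inequality,
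\[
(9k)^{2q}\,p_\pi(ck^2)^{\eps q/4}\ge1-o(1)\qquad(q\to\infty).
\]
Thus $p_\pi(ck^2)\ge(9k)^{-8/\eps}$ for every $\pi\in S_k$. Theorem \ref{thm:transfer} applies, and $\eps$ is arbitrary.
\end{proof}

\section{Further questions}

The main problem left open is to evaluate the formula.

\begin{question}
What is $\kappa$? Is the infimum defining $\mu_*$ attained by a finite permutation $\sigma$?
\end{question}

Our proof gives no bound on the length of a nearly optimal $\sigma$, and so no rate of convergence in Corollary \ref{c:limits}.

\begin{question}
Is there an algorithm which computes $\kappa$ to any prescribed accuracy?
\end{question}

To find $\pi$ we used the hypothesis \eqref{e:hyp} only once, for the permutation $\pi^+$ obtained by adding a ruler. We do not know that a sparse ruler changes the threshold of an individual permutation only slightly. If it does, our argument answers the following question positively.

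\begin{question}
In a sequence of independent uniform random numbers, is it true with high probability that every $\pi\in S_k$ appears among the first $(1+o(1))\,n(\pi)$ terms?
\end{question}

\section{Appendix: Construction of the tubes}

We use the fact that a Lipschitz graph is nearly linear at most scales. This is the simplest case of the square function estimates in Jones's traveling salesman theorem \cite{jones}.

\begin{proof}[Proof of Lemma \ref{l:tubes}]
Join the given points by a polygonal path from $(0,0)$ to $(L,L)$. It has the form $y-x=f(x+y)$ with $f(0)=0$ and $|f'|\le1$. Choose a multiple $L'$ of $K^{K^2}$ with $2L\le L'\le3L$, and extend $f$ by zero to $[0,L']$.

Let $f_j$ be the linear interpolation of $f$ at the multiples of $K^j$. Then $f'_j$ is the average of $f'$ over intervals of length $K^j$. So the functions $f'_{j-1}-f'_j$, for $1\le j\le K^2$, are orthogonal in $L^2[0,L']$, and their squared norms add up to at most $L'$. One of these squared norms is at most $L'/K^2$, and for this $j$ the Cauchy--Schwarz inequality gives
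\[
\int_0^{L'}|f'_{j-1}-f'_j|\le L'/K .
\]

Put $\ell=K^j$, and cut $[0,L']$ into $q=L'/\ell$ intervals $I$ of length $\ell$. Round the values of $f$ at their endpoints down to multiples of $\ell/K$, and let $g$ be the linear interpolation of the rounded values. We have $|f-f_{j-1}|\le\ell/K$ and $|f_j-g|\le\ell/K$, and $f_{j-1}-f_j$ vanishes at the endpoints of each $I$. Hence $|f-g|\le n_I\ell/K$ on $I$, where
\[
n_I=2+\Big\lceil\frac K\ell\int_I|f'_{j-1}-f'_j|\Big\rceil,\qquad\sum_In_I\le4q .
\]

The tube determined by $g$ and $(n_I)$ is the set of $(x,y)$ such that, for some $I$, we have $x+y\in I$ and $|y-x-g(x+y)|\le n_I\ell/K$. It contains the given points, and its area is $\sum_In_I\ell^2/K\le12L\ell/K$. There are at most $(2K+3)^q$ choices for $g$ and at most $\binom{4q}{q}\le16^q$ choices for $(n_I)$. So the number of tubes of scale $\ell$ is at most $(50K)^q\le(50K)^{3L/\ell}$.
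\end{proof}

\begin{thebibliography}{99}

\bibitem{abllp} A. Abrams, E. Babson, H. Landau, Z. Landau and J. Pommersheim, \emph{A central limit theorem for repeating patterns}, arXiv:1204.2872.

\bibitem{aizenman-grimmett} M. Aizenman and G. Grimmett, \emph{Strict monotonicity for critical points in percolation and ferromagnetic models}, J. Stat. Phys. 63 (1991), 817--835.

\bibitem{aldous} D. J. Aldous, \emph{Weak concentration for first passage percolation times on graphs and general increasing set-valued processes}, arXiv:1604.06418.

\bibitem{alon} N. Alon, \emph{Asymptotically optimal induced universal graphs}, Geom. Funct. Anal. 27 (2017), 1--32.

\bibitem{adt} D. J. Altschuler, Q. Dubroff and K. Tikhomirov, \emph{Online permutation embedding: optimal stopping and scaling laws}, arXiv:2608.19050.

\bibitem{arratia} R. Arratia, \emph{On the Stanley--Wilf conjecture for the number of permutations avoiding a given pattern}, Electron. J. Combin. 6 (1999), N1.

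\bibitem{vdberg} J. van den Berg, \emph{A note on disjoint-occurrence inequalities for marked Poisson point processes}, J. Appl. Probab. 33 (1996), 420--426.

\bibitem{gouere-theret} J.-B. Gou\'er\'e and M. Th\'eret, \emph{Continuity of the time constant in a continuous model of first passage percolation}, arXiv:2011.13595.

\bibitem{hammersley} J. M. Hammersley, \emph{A few seedlings of research}, Proc. Sixth Berkeley Symp. Math. Statist. Probab., Vol. I (1972), 345--394.

\bibitem{he-kwan} X. He and M. Kwan, \emph{Universality of random permutations}, Bull. Lond. Math. Soc. 52 (2020), 515--529.

\bibitem{jones} P. W. Jones, \emph{Rectifiable sets and the traveling salesman problem}, Invent. Math. 102 (1990), 1--15.

\bibitem{kingman} J. F. C. Kingman, \emph{Subadditive ergodic theory}, Ann. Probab. 1 (1973), 883--909.

\bibitem{last-penrose} G. Last and M. Penrose, \emph{Lectures on the Poisson Process}, Cambridge University Press, 2017.

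\bibitem{logan-shepp} B. F. Logan and L. A. Shepp, \emph{A variational problem for random Young tableaux}, Adv. Math. 26 (1977), 206--222.

\bibitem{stanley} R. P. Stanley, \emph{Longest alternating subsequences of permutations}, Michigan Math. J. 57 (2008), 675--687.

\bibitem{sudijono} T. Sudijono, \emph{A linear variance bound for ballistic deposition}, arXiv:2609.24056.

\bibitem{vershik-kerov} A. M. Vershik and S. V. Kerov, \emph{Asymptotics of the Plancherel measure of the symmetric group and the limiting form of Young tables}, Soviet Math. Dokl. 18 (1977), 527--531.

\end{thebibliography}

\end{document}
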